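\documentclass[10pt,reqno]{amsart}
\usepackage[text={160mm,240mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ho}{\mathrm H}
\newcommand{\SK}{\mathcal S_0^2}
\newcommand{\SL}{\mathcal S_0^{Lee}}
\newcommand{\KL}{\mathrm{KhR}_{Lee}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title{Skein lasagna modules detect the Seifert genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the lasagna $s$-invariant of Ren and Willis determines the Seifert genus: if $E_K$ is the exterior of a knot $K\subset S^3$ and $\ell$ is its longitude, then $s(E_K\times I;\ell)=2g(K)+1$. More generally, Lee skein lasagna modules determine the Thurston norm of a non-split link exterior. It follows that the genus of any knot can be read off from the ordinary Rasmussen invariant of a link built from a Heegaard diagram of $E_K$. The main geometric step is that $M\times I$ is a Stein domain for every taut sutured manifold $M$ with sutures on each boundary component, and for every knot exterior $M$.
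\end{abstract}

\maketitle

\section{Introduction}

Morrison, Walker and Wedrich \cite{MWW22} extended Khovanov homology to an invariant $\SK(W;L)$ of a compact oriented smooth $4$-manifold $W$ and a framed oriented link $L\subset\partial W$. Ren and Willis \cite{RW26} studied its Lee deformation $\SL(W;L)$. This filtered vector space contains a canonical generator $x_{\alpha,0}$ for each class $\alpha\in\Ho_2(W,L)$ with boundary $[L]$. The filtration degree of $x_{\alpha,0}$ is the \emph{lasagna $s$-invariant} $s(W;L;\alpha)$. We work over $\Q$ throughout.

Heegaard Floer homology determines the Seifert genus and the Thurston norm \cite{OS04,OS08}. It is natural to ask whether the invariants built from Khovanov homology do so too. The following results are the closest that we know.
\begin{itemize}
\item Khovanov homology detects the unknot, by a comparison with instanton homology \cite{KM11}.
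\item Lasagna $s$-invariants bound the genus function of a $4$-manifold, and the bound is sharp for certain knot traces \cite{RW26}. For knot traces they are concordance invariants, so there they cannot see the Seifert genus.
\item The Floer lasagna modules of Chen \cite{Che22} have been studied for knot traces in \cite{McC26,AGL26,Zhu26}. Zhu \cite{Zhu26} showed that the module of a knot trace with its dual knot vanishes only for the $0$-framed unknot. His proof uses unknot detection in knot Floer homology.
\end{itemize}

We answer the question by thickening the knot exterior. Let $I=[0,1]$. For a $3$-manifold $M$, we place curves on $\partial M$ and surfaces in $M$ at the level $\frac12$ of $M\times I$, and we frame the curves by $\partial M$. For a knot exterior there is only one relative class bounded by the longitude, and we omit it from the notation.

\begin{theorem}\label{thm:genus}
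Let $K\subset S^3$ be any knot, with exterior $E_K$ and longitude $\ell$. Then
\[ s(E_K\times I;\ell)=2g(K)+1. \]
Moreover, every minimal genus Seifert surface represents a nonzero class in $\SK(E_K\times I;\ell)$.
\end{theorem}

There is a version involving only the Rasmussen invariant of links in $S^3$ \cite{Ras10,BW08}. Write $E_K$ as a handlebody $V$ with $2$-handles attached along oriented curves $b_1,\dots,b_m$, and draw $\ell$ on $\partial V$ away from them. There are unique integers $a_i$ with $[\ell]+\sum a_i[b_i]=0$ in $\Ho_1(V)$. Let $C_r\subset\partial V$ consist of $\ell$ and, for each $i$, of $r+\max(a_i,0)$ parallel copies of $b_i$ and $r+\max(-a_i,0)$ parallel copies of $-b_i$. Embed $V$ in $S^3$ as a thickened planar wedge of circles. Let $e_k$ be the embedding obtained by putting $k$ right-handed full twists into each handle.

\begin{theorem}\label{thm:classical}
There are $k_0$ and $r_0$ such that for all $k\ge k_0$ and $r\ge r_0$,
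\[ 2g(K)=1-|C_r|-s\bigl(e_k(C_r)\bigr), \]
where $|C_r|$ is the number of components.
\end{theorem}

Norm-minimizing surfaces in a link exterior may be disconnected, so there we use a variant of $s$; compare \cite{MWW24}. Let $\lambda_\alpha$ be the coefficient of $x_{\alpha,0}$ in the canonical basis, and let $q$ denote the filtration degree. Set
\[ s^-(W;L;\alpha)=\inf\{q(v): v\in\SL(W;L),\ \lambda_\alpha(v)\ne0\}. \]

\begin{theorem}\label{thm:norm}
Let $M$ be the exterior of a link in a rational homology sphere, and assume that $M$ is irreducible with incompressible boundary. For $0\ne\phi\in\Ho_2(M,\partial M)$, let $L_\phi\subset\partial M$ represent $\partial\phi$ by coherently oriented essential curves on each torus. Then the Thurston norm of $\phi$ is
\[ \|\phi\|=\min_\alpha\, s^-(M\times I;L_\phi;\alpha), \]
where $\alpha$ runs over the relative classes with boundary $[L_\phi]$. Every incompressible norm-minimizing surface with boundary $L_\phi$ and no closed components is nonzero in $\SK(M\times I;L_\phi)$.
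\end{theorem}

The geometric input is the next theorem. Recall that Weinstein domains are Stein after deformation \cite{CE12}. A \emph{Liouville hypersurface} in a contact $3$-manifold is a compact surface on which some contact form restricts to a Liouville form.

\begin{theorem}\label{thm:stein}\quad
\begin{enumerate}
\item Let $(M,\gamma)$ be a taut sutured manifold with no closed components and no toral sutures, such that every component of $\partial M$ meets $\gamma$. Then $M\times I$ has a Weinstein structure in which $\partial M\times\{\frac12\}$ is convex with dividing set $\gamma$.
\item Let $S\subset M$ be a minimal genus Seifert surface in a knot exterior, or a surface as in the last sentence of Theorem \ref{thm:norm}. Then $M\times I$ has a Weinstein structure in which $S\times\{1\}$ is a Liouville hypersurface and $c_1$ vanishes on each component of $\partial M$.
\end{enumerate}
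\end{theorem}

\begin{remark}
Eliashberg and Thurston \cite{ET98} used a taut foliation on a closed $3$-manifold to put a symplectic form with weakly convex boundary on its product with $I$. We need Weinstein handles, so we work directly with Gabai's hierarchies \cite{Gab83}. Contact structures were built along hierarchies by Honda--Kazez--Mati\'c \cite{HKM02} and Colin--Honda \cite{CH05}. Our proof is a $4$-dimensional version of that idea, using the handles of Avdek \cite{Avd21}.
\end{remark}

To use Theorem \ref{thm:stein} we need a Bennequin inequality for lasagna fillings. For a Legendrian link $L\subset\partial W$, let $\tb(L;\alpha)$ be the intersection number of $\alpha$ with its push-off along the contact framing. Let $\rot(L;\alpha)$ be the Chern number of $\alpha$ relative to the tangent field of $L$. If $\alpha$ is represented by a Seifert surface in $\partial W$, these are the usual invariants.

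\begin{proposition}\label{prop:benn}
Let $L\neq\varnothing$ be an oriented Legendrian link in the boundary of a connected Weinstein domain $W$, and let $\partial\alpha=[L]$. Frame $L$ so that $\alpha\cdot\alpha=0$. Then
\[ s^-(W;L;\alpha)\ge\tb(L;\alpha)+|\rot(L;\alpha)|. \]
\end{proposition}

\begin{remark}
For embedded surfaces this is the slice-Bennequin inequality of \cite{AM97,LM98}. It has Khovanov-theoretic proofs in $B^4$ \cite{Pla06,Shu07} and in $\natural^n S^1\times B^3$ \cite{MMSW23}. A bound of this type was conjectured for the empty link in \cite[Conjecture 6.19]{RW26}. Our proof uses the basis of Akhmechet \cite{Akh20}, with many punctures as in \cite{Win21}. This lifts the vertex model for the Jones polynomial \cite{Tur88}, and we combine it with the Stokes argument from Legendrian contact homology \cite{Chk02}.
\end{remark}

\noindent\textbf{Organization of the paper.} Section \ref{sec:las} collects what we use about skein lasagna modules. Section \ref{sec:stein} proves Theorem \ref{thm:stein}, and Section \ref{sec:cable} proves Proposition \ref{prop:benn}. These two sections are independent. Section \ref{sec:main} deduces Theorems \ref{thm:genus}--\ref{thm:norm}, and Section \ref{sec:q} lists some questions.

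\section{Skein lasagna modules}\label{sec:las}

We follow the conventions of \cite{RW26}. Filtrations are increasing, and a dot has degree $2$. A filling with surface $\Sigma$ and label $v$ has filtration degree $q(v)-\chi(\Sigma)$. An element of $\SL(W;L)$ has degree at most $d$ if it is a combination of fillings of degree at most $d$. The filtration is compatible with a $\Z/4$-grading. We always frame $L$ so that $\alpha\cdot\alpha=0$. We use the following facts.

\smallskip
\noindent\textbf{(L1)} \cite{Lee05,Ras10,BW08,RW26}. For $L\subset S^3$ of total framing zero, $\KL(L)$ is the filtered dual of the Lee homology of $L$. It has a basis $x_o$ indexed by orientations. For the given orientation, $q(x_o)=1-s(m(L))$, where $m(L)$ is the mirror. If $L\ne\varnothing$, then $x_o$ is a sum of two $\Z/4$-homogeneous elements whose degrees differ by $2$, each a combination of $x_o$ and $x_{\bar o}$ with nonzero coefficients. A cobordism $\Sigma$ raises $q$ by at most $-\chi(\Sigma)$. It sends $x_o$ to a sum of nonzero multiples of generators, one for each orientation of $\Sigma$ extending $o$.

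\smallskip
\noindent\textbf{(L2)} \cite[Section 4]{RW26}. The space $\SL(W;L)$ has a basis $x_{\alpha_+,\alpha_-}$, indexed by pairs of classes in $\Ho_2(W,L)$ bounded by complementary sublinks. Consider a filling $\Sigma$ labelled by canonical generators. It is a sum of nonzero multiples of $x_{[\Sigma_+],[\Sigma_-]}$, over the splittings $\Sigma=\Sigma_+\sqcup\Sigma_-$ for which reversing $\Sigma_-$ induces the orientations in the labels. A dot on $\Sigma_\pm$ multiplies the corresponding term by $\pm1$.

\smallskip
\noindent\textbf{(L3)} \cite{MN22}, \cite[Sections 2 and 5]{RW26}. Let $W$ be obtained from $B^4$ by attaching $2$-handles along $K_1,\dots,K_m$, and draw $L$ in their complement. The class $\alpha$ is determined by its intersection numbers $a_i$ with the cocores. For $r\in\Z_{\ge0}^m$, let $L_r\subset S^3$ be the union of $L$ with $r_i+\max(\pm a_i,0)$ framed parallels of $\pm K_i$. Put $n(r)=\sum(|a_i|+2r_i)$. Capping the parallels by cores gives a map
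\[ \Phi_r\colon\KL(L_r)\to\SL(W;L;\alpha),\qquad q(\Phi_r v)\le q(v)-n(r). \]
Every filling of degree $d$ in the class $\alpha$ equals $\Phi_r(v)$ for some $r$ and $v$ with $q(v)\le d+n(r)$. An \emph{annulus map} $\KL(L_r)\to\KL(L_{r+e_i})$ creates two oppositely oriented parallels of $K_i$, joined by an annulus. Its composite with $\Phi_{r+e_i}$ is zero if the annulus is undotted, and is $\pm\Phi_r$ if the annulus carries a dot.

\smallskip
\noindent\textbf{(L4)} \cite{MN22}, \cite[Section 5.1]{RW26}. In the setting of (L3), $\SK(W;L;\alpha)$ is the direct limit of the symmetrized groups $\mathrm{KhR}_2(L_r)$ along dotted annulus maps. So a class in $\mathrm{KhR}_2(L_r)$ that represents zero is killed by a composite of dotted annulus maps and symmetrizers. This composite is a rational combination of dotted cobordism maps. The same combination gives a filtered lift to the Lee complexes, which preserves the class represented in $\SL(W;L)$.

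\begin{lemma}\label{lem:basic}
Assume $L\ne\varnothing$.
\begin{enumerate}
\item $s(W;L;\alpha)\ge s^-(W;L;\alpha)+2$.
\item If $S\subset W$ is a framed surface bounded by $L$ with no closed components, then $\lambda_{[S]}(S)\neq0$, so $s^-(W;L;[S])\le-\chi(S)$. If $S$ is connected, then $s(W;L;[S])\le2-\chi(S)$.
\item Attaching $2$-handles to $W$ away from $L$ does not increase $s^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (L1) and (L2), $x_{\alpha,0}$ is a sum of two $\Z/4$-homogeneous elements whose degrees differ by $2$, and $\lambda_\alpha$ is nonzero on both. Both have filtration degree at least $s^-$, so one has degree at least $s^-+2$. This proves (1).

Part (2) follows from (L2). For connected $S$, the sum of $S$ and the dotted $S$ is a nonzero multiple of $x_{[S],0}$.

For (3), the map induced by inclusion is filtered, and it is injective on $\Ho_2(\,\cdot\,,L)$. By (L2) it sends distinct canonical generators to nonzero multiples of distinct canonical generators.
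\end{proof}

\section{Sutured hierarchies and Weinstein structures on $M\times I$}\label{sec:stein}

\subsection{Decompositions}
We regard $\gamma$ as an oriented multicurve that splits $\partial M$ into $R_+$ and $R_-$. The surface $R_+$ is oriented as $\partial M$ and $R_-$ oppositely, so $\partial R_\pm=\gamma$. The pair $(M,\gamma)$ is \emph{taut} if $M$ is irreducible and $R_+\cup R_-$ is incompressible and norm-minimizing relative to a neighborhood of $\gamma$.

Let $S\subset M$ be a properly embedded oriented surface with $c=\partial S$ transverse to $\gamma$. Cutting along $S$ gives a manifold $M'$ whose boundary contains two copies $S_\pm$ of $S$, where $S_+$ is oriented as $\partial M'$. The decomposed sutured manifold $(M',\gamma')$ is defined by $R'_\pm=(R_\pm\setminus c)\cup S_\pm$.

\begin{theorem}[{\cite[Theorem 4.2]{Gab83}}; see also {\cite[Section 8]{Juh08}}]\label{thm:gabai}
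A sutured manifold as in Theorem \ref{thm:stein}(1) becomes a product $(R\times[-1,1],\partial R\times\{0\})$ after finitely many decompositions along connected surfaces with nonempty boundary. Each surface meets each component of the current $R_\pm$ either in parallel arcs or in parallel, coherently oriented, nonseparating closed curves, apart from curves that are parallel to a suture and oriented like it.
\end{theorem}

In Gabai's convention the last kind of curve lies in the sutured annuli. Pushing it into $R_+$ does not change the decomposition.

Call the components of $\partial M\setminus(\gamma\cup c)$ \emph{faces}, and orient them as parts of $R_\pm$. Suppose that $R_\pm$ has no closed components. Then a surface in Theorem \ref{thm:gabai} has the following property.
\begin{quote}
(E) From each face there is a path to $\gamma$ that leaves every face on its way through an edge oriented as the boundary of that face.
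\end{quote}
Indeed, a face bordered by an arc of $c$ meets $\gamma$. From an annulus between nonseparating curves we can cross to the complementary face, and we can cross the curves parallel to a suture in the outward direction.

By (E), $R'_\pm$ has no closed components either, since a path as in (E) could never leave the faces of such a component. Hence (E) holds at every step of the hierarchy, and the final surface $R$ has no closed components.

\subsection{Adapted forms}
A $1$-form $\beta$ on $\partial M$ is \emph{adapted} to $\gamma$ if $\beta>0$ along $\gamma$ and $d\beta>0$ on the interiors of the oriented surfaces $R_\pm$. We use two results of Giroux \cite{Gir91}. If a contact form restricts to an adapted form on a closed surface, then the surface is convex with dividing set $\gamma$. Conversely, a convex surface with dividing set $\gamma$ can be isotoped so that some contact form restricts to any prescribed adapted form.

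\begin{lemma}\label{lem:form}
If (E) holds, there is an adapted form $\beta$ on $\partial M$ that is positive along $c$.
\end{lemma}

\begin{proof}
We first give positive lengths to the edges of $\gamma\cup c$, counting a closed curve without vertices as an edge, so that the signed length of the boundary of each face is positive. Start with all lengths equal to $1$. For a given face, add a large constant to each edge crossed by its path in (E), including the final edge of $\gamma$. This increases the sum for the given face and for the face across the final edge, and it changes no other sum. Do this for every face.

Choose a form $\beta_0$ that is positive along the edges and has these integrals. Choose a $2$-form $\omega$ that is positive on the interiors of $R_\pm$ and has the same integral as $d\beta_0$ on each face. Then $\omega-d\beta_0$ represents zero in $\Ho^2(\partial M,\gamma\cup c;\mathbb R)$. So it has a primitive $\beta_1$ whose pullback to the edges vanishes. Take $\beta=\beta_0+\beta_1$.
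\end{proof}

\begin{lemma}\label{lem:cut}
Let $\beta$ be as in Lemma \ref{lem:form}, and let $S$ have no closed components. Write $\partial M'$ as the union of $\partial M$ cut along $c$, the surfaces $S_\pm$, and collars between them. There are a Weinstein form $\sigma$ on $S$ and a form $\beta'$ adapted to $\gamma'$ such that $\beta'=\beta$ on the first part and $\beta'=\sigma$ on both $S_+$ and $S_-$. On the collars, $\beta'$ is a positive multiple of $d\theta$, where $\theta$ is a coordinate on $c$.
\end{lemma}

\begin{proof}
Choose oriented coordinates $(t,\theta)$ near $c=\{t=0\}$ in $\partial M$, such that $\beta=f\,d\theta$ with $f>0$. Here $R_\pm=\{\pm\partial_tf\ge0\}$. The curve $\gamma$ is locally a graph over $\theta$, with $R_+$ on the side of smaller $t$.

The surface $S_+$ is joined to the side $t\ge0$ by a collar $[-2,0]\times c$. In this collar, draw $\gamma'$ as a graph over $c\cap R_-$ that lies in $t>-1$ and agrees with $\gamma$ near $t=0$. Choose a function $g$ on the collar that is positive on the $S_+$ side of $\gamma'$ and negative on the other side. Require that $g=\partial_tf$ near $t=0$ and that $g=\eta e^t$ near $t=-2$, for a constant $\eta>0$. First take $\eta$ and $\int|g|\,dt$ small. Then add a positive bump supported in $-2<t<-1$, so that
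\[ \eta e^{-2}+\int_{-2}^0g(t,\theta)\,dt=f(0,\theta). \]
Integrating $g$ extends $f$ over the collar, with $f=\eta e^t$ near $t=-2$. The extension is positive, because it is unimodal in $t$ with positive end values.

Treat the side $t\le0$ in the same way, with $f=\eta e^{-t}$ near $t=2$. Since $S$ has no closed components, it carries a Weinstein form $\sigma$ equal to $\eta e^td\theta$ near its boundary. Use it on both $S_+$ and $S_-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stein}}
We recall Avdek's construction \cite{Avd21}. Let $S_\pm$ be disjoint copies of a Weinstein surface $(S,\sigma)$ in the boundary of a Weinstein domain $W'$, such that a contact form restricts to $\sigma$ on both. They have neighborhoods $N_\pm=[-\epsilon,\epsilon]\times S$, with corners rounded and with contact form $dz+\sigma$. Attaching $S\times[-1,1]\times[-\epsilon,\epsilon]$ along $N_+\sqcup N_-$ gives a Weinstein domain $W$. Its contact boundary is obtained by removing $N_\pm$ and gluing the convex surfaces $\partial N_\pm$ by $(z,p)\mapsto(-z,p)$.

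For this gluing we may use the collars generated by the contact vector field $z\partial_z+Z$, where $Z$ is the Liouville field of $\sigma$. This field is tangent to $\{z=0\}$ and directs its characteristic foliation. Now let $G'\subset\partial W'$ be a surface that equals $\{z=0\}$ near $N_\pm$. Then $G'\setminus(S_+\cup S_-)$ closes up to a smooth surface $G\subset\partial W$, running over the handle along $\partial S\times[-1,1]\times\{0\}$. The characteristic foliation of $G$ is obtained by joining the leaves that end at corresponding points of $\partial S_+$ and $\partial S_-$.

\begin{proof}[Proof of (1)]
We induct on the length of the hierarchy. For a product, $M\times I=R\times D^2$ has the product Weinstein structure. The surface $\partial M\times\{\frac12\}$ is the union of two opposite pages of the trivial open book. It is convex, and its dividing set is the binding.

Suppose that the statement holds for $(M',\gamma')$, the result of decomposing $(M,\gamma)$ along $S$. Take $\beta$, $\beta'$ and $\sigma$ from Lemmas \ref{lem:form} and \ref{lem:cut}. After an isotopy, a contact form on $\partial(M'\times I)$ restricts to $\beta'$ on $G'=\partial M'\times\{\frac12\}$. Attach Avdek's handle along $S_\pm\times\{\frac12\}$.

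The resulting domain is an oriented interval bundle over $M'\cup(S\times[-1,1])=M$. So it is $M\times I$, and $G=\partial M\times\{\frac12\}$. The characteristic foliation of $G$ is that of $\beta$, with annuli foliated by the lines $\theta=\mathrm{const}$ inserted along $c$. Up to isotopy this is the foliation of $\beta$. Hence $G$ is convex with dividing set $\gamma$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $M'$ be $M$ cut along $S$. Let $\gamma'$ consist of the cores of the annuli of $\partial M\setminus\partial S$, together with two oppositely oriented essential curves on each torus that misses $S$. Then $M'$ is irreducible and $R'_\pm$ is incompressible. A competitor for $R'_+\cup R'_-$ of smaller norm would represent $2[S]$ in $\Ho_2(M,\partial M)$ with norm less than $2\|[S]\|$. So $(M',\gamma')$ is taut.

Apply (1) to $(M',\gamma')$. Realize an adapted form that equals one Weinstein form $\sigma$ on both $S_\pm$ and is nonsingular on the annuli between them. Attaching Avdek's handle gives $M\times I$ as before. For small $\epsilon$, the parallel copies $\{z=\pm2\epsilon\}$ of $S_+$ are Liouville hypersurfaces that miss the attaching region. They are isotopic to $S\times\{0\}$ and $S\times\{1\}$.

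Each torus of $\partial M\times\{\frac12\}$ either has a nonsingular characteristic foliation or is convex with essential dividing curves. In both cases $c_1$ vanishes on it.
\end{proof}

\section{Winding numbers and cables of Legendrian links}\label{sec:cable}

The \emph{weight} of an orientation of a cable is the vector whose $i$-th entry is the signed number of strands along the $i$-th companion. The main step toward Proposition \ref{prop:benn} is the following.

\begin{proposition}\label{prop:cable}
Let $\Lambda_1\cup\dots\cup\Lambda_m$ be an oriented Legendrian link in the standard $\mathbb R^3$. Let $Q$ be its linking matrix for the framings $\tb(\Lambda_i)-1$. Let $C$ be the cable with these framings and with $n_i$ strands along $\Lambda_i$, oriented with weight $w$. Then the Lee homology of $C$ contains a nonzero combination of canonical generators of weight $w$ whose filtration level is at least
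\[ \sum_i n_i+w^{T}Qw+\Bigl|\sum_i w_i\,\rot(\Lambda_i)\Bigr|. \]
\end{proposition}

\subsection{Oriented states}
We use the Frobenius algebra $\Q[H][X]/(X^2-HX)$ over $\Q[H]$ \cite{BN05}. With $Y=X-H$, we have
\[ XY=0,\qquad \Delta(1)=X\otimes1+1\otimes Y,\qquad \Delta(X)=X\otimes X,\qquad \Delta(Y)=Y\otimes Y. \]
Setting $H=2$ gives Lee's algebra. Define a grading $\delta$ by $\delta(1)=1$ and $\delta(X)=-1$, and let $H$ have degree $-2$.

Let $[\mathsf D]$ be the cube complex of a planar diagram $\mathsf D$, with no grading shifts. Consider an element in the homological degree of the oriented resolution of an orientation $o$. Its usual bidegree is
\begin{equation}\label{eq:deg}
(0,\ \delta+\mathrm{writhe}(\mathsf D,o)).
\end{equation}

Fix either checkerboard coloring of $\mathsf D$. For a circle in a resolution, put $(Z,h)=(X,H)$ if the region just outside it is white, and $(Z,h)=(Y,-H)$ otherwise. A \emph{state} $\rho$ is a resolution together with an orientation of each circle. Define $b_\rho$ and $u_\rho$ to be the tensor products of the following labels.
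\[
\begin{array}{c|cc}
 & \text{counterclockwise} & \text{clockwise}\\ \hline
b_\rho & 1 & Z\\
u_\rho & 1-Z/h & Z
\end{array}
\]
The $b_\rho$ form a basis of $[\mathsf D]$, and the $u_\rho$ form a basis after inverting $H$. Both have degree $\delta=\rot(\rho)$, the total rotation number.

A state orients the edges of $\mathsf D$, so it has a winding number around each region. The winding numbers determine the orientations of the edges. We call $\rho'$ \emph{lower} than $\rho$ if its winding numbers are all at most those of $\rho$ and are not all equal to them. Thus $u_\rho$ is $b_\rho$ plus lower terms.

\begin{lemma}\label{lem:saddle}
Consider a saddle map applied to a state $\rho$. If the orientation does not extend over the saddle, then $u_\rho\mapsto0$, and $b_\rho$ maps to lower terms. If it extends, giving a state $\rho'$, then $u_\rho\mapsto\kappa u_{\rho'}$, and $b_\rho$ maps to $\kappa b_{\rho'}$ plus lower terms. Here $\kappa=1$ if the saddle decreases $\rot$. Otherwise $\kappa=H$ or $-H$, according as the saddle arc lies in a white or a black region.
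\end{lemma}

\begin{proof}
Take $(Z,h)$ for the outer circle, and put $Z'=Z-h$. For two circles side by side, the maps are
\begin{gather*}
1\otimes1\mapsto\underline1,\qquad 1\otimes Z\mapsto Z,\qquad Z\otimes1\mapsto Z,\qquad Z\otimes Z\mapsto\underline{hZ},\\
1\mapsto\underline{-h\,1\otimes1}+Z\otimes1+1\otimes Z,\qquad Z\mapsto\underline{Z\otimes Z}.
\end{gather*}
For nested circles, with the outer one written first, they are
\begin{gather*}
1\otimes1\mapsto1,\qquad 1\otimes Z'\mapsto\underline{-h}+Z,\qquad Z\otimes1\mapsto\underline Z,\qquad Z\otimes Z'\mapsto0,\\
1\mapsto\underline{1\otimes Z'}+Z\otimes1,\qquad Z\mapsto\underline{hZ\otimes1}+Z\otimes Z'.
\end{gather*}
The underlined terms preserve the winding numbers, and the others are lower. This proves the claims for $b_\rho$.

The label of a circle in $u_\rho$ is a multiple of $X$ if the region on its left is white, and a multiple of $Y$ otherwise. So $u_\rho$ maps to zero in the first case and to a multiple of $u_{\rho'}$ in the second. The leading terms give the coefficient.
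\end{proof}

Note that $\kappa$ depends only on the orientations and colors near the saddle arc.

The graded complex for the winding numbers is a direct sum over orientations of the edges. Each summand is a tensor product over the crossings, with factors of three kinds.
\begin{itemize}
\item At a \emph{straight} crossing, both strands keep their directions. One resolution is compatible, and the factor is $\Q[H]$.
\item At a \emph{descending} crossing, both over-edges point in and both under-edges point out. The arcs of the $0$-resolution turn left, and those of the $1$-resolution turn right. The factor is $\Q[H]\xrightarrow{1}\Q[H]$, which is acyclic.
\item At an \emph{ascending} crossing, the directions are the opposite ones. The factor is $\Q[H]\xrightarrow{\pm H}\Q[H]$.
\end{itemize}
After inverting $H$, the complex $[\mathsf D]$ itself splits in this way in the basis $u_\rho$. Its homology then has the basis $u_o$ given by the oriented resolutions of the orientations $o$ of the link. These are Lee's generators, up to units.

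\subsection{The area filtration}
Let $D$ be a diagram with oriented components $D_1,\dots,D_m$. Take $n_i$ blackboard parallels of $D_i$. Insert a box containing an $(n_i,n_i)$-tangle diagram $T_i$, away from the crossings of $D$, and call the result $D(T)$. Put a puncture in each region of $D$, away from the bands of parallel strands.

A state of $D(T)$ determines a \emph{flow} $c$, which is the integral $1$-cycle on the graph $D$ with the same winding numbers at the punctures. By Lemma \ref{lem:saddle}, the $b_\rho$ with flow $c$ span a subquotient complex $G_c(D;T)$. We write $G_w$ when $c=\sum w_iD_i$.

At a crossing $v$ of $D$, let $j_v(c)$ be the outflow minus the inflow along the over-strand. Summing over the grid of crossings of $D(T)$ near $v$ gives
\begin{equation}\label{eq:jump}
j_v(c)=2\,(\#\text{ascending}-\#\text{descending}).
\end{equation}
Hence \emph{$G_c$ is acyclic if $j_v(c)<0$ for some $v$}. If all $j_v(c)$ vanish, then $c=\sum w_iD_i$ for some $w$.

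Let $U$ be the Lagrangian projection of the standard Legendrian unknot, with its crossing changed. It has writhe $+1$ and rotation number $0$.

\begin{lemma}\label{lem:area}
Let $D$ be a generic Lagrangian projection of a Legendrian link. There are grading-preserving $\Q[H]$-linear maps
\[ \iota\colon\Ho(G_w(D;T))\to\Ho[D(T)],\qquad \pi_i\colon\Ho[U(T_i)]\to\Ho(G_{w_i}(U;T_i)). \]
After inverting $H$, we have $\iota(u_o)=u_o$. The map $\pi_i$ sends $u_o$ to $u_o$ if $o$ has weight $w_i$, and to zero otherwise.
\end{lemma}

\begin{proof}
Let $A(c)$ be the sum of the winding numbers of $c$, weighted by the areas of the regions. By Lemma \ref{lem:saddle}, the states with $A\le0$ and those with $A<0$ span subcomplexes $F_{\le0}$ and $F_{<0}$. The quotient $F_{\le0}/F_{<0}$ is the direct sum of the $G_c$ with $A(c)=0$.

Use the contact form $dz-y\,dx$, and let $l_v>0$ be the height difference at $v$. Since $y\,dx=dz$ along the link, Stokes' theorem gives
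\[ A(c)=-\int_cy\,dx=\sum_vj_v(c)\,l_v. \]
So $F_{<0}$ is acyclic, and $\Ho(F_{\le0})\cong\bigoplus_w\Ho(G_w)$. The inclusion of $F_{\le0}$ defines $\iota$.

For $U$ the sign in this formula is reversed, so $G_c$ is acyclic when $A(c)>0$. Thus $F_{\le0}$ carries all the homology, and its projection to $G_{w_i}$ defines $\pi_i$.

In both cases each cycle $u_o$ lies in the localization of $F_{\le0}$, and it projects to the summand given by its weight.
\end{proof}

\subsection{Independence of the companion}
We now show that $\Ho(G_w(D;T))$ does not depend on $D$, up to a grading shift. Let $O$ be a round circle. We color $O(T_i)$ and $U(T_i)$ so as to match $D(T)$ on the $i$-th box.

First let $a=(a_1,\dots,a_m)$ be a tuple of crossingless tangles, and put $\cM_D(a)=\Ho(G_w(D;a))$. By \eqref{eq:jump}, a state of $G_w$ with no descending crossing has only straight crossings. So it is an orientation $o$ of $D(a)$ of weight $w$. These states all have the same writhe, and hence lie in one homological degree, which does not depend on $a$. The spectral sequence of the winding numbers therefore collapses. It follows that $\cM_D(a)$ is free, with one generator in degree $\rot(o)$ for each such $o$.

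We regard $\cM_D(a)$ as a lattice in its localization, which has the basis $u_o$. The indexing set does not depend on $D$. Order the crossings in the boxes before the others. Then Lemma \ref{lem:saddle} shows that the action on this basis of a saddle inside a box does not depend on $D$ either. Also, $\rot(o)$ is $\sum w_i\rot(D_i)$ plus the turning inside the boxes.

We compare $\cM_D(a)$ with the lattice $\cM(a)=\bigotimes_i\cM_O(a_i)$. Let $E$ be the set of orientations of weight $w$ of the parallel strands outside the boxes, written as sequences of signs. Each $o$ determines an element $\eps(o)\in E$. So a function $\nu\colon E\to\{\pm1\}$ acts diagonally, by $u_o\mapsto\nu(\eps(o))u_o$.

\begin{lemma}\label{lem:sign}
There is $\nu\colon E\to\{\pm1\}$ such that $\cM_D(a)=\nu\,\cM(a)$ for all crossingless $a$.
\end{lemma}

\begin{proof}
We induct on $\sum n_i$. An innermost closed circle in a box tensors both lattices with the same module, so we may assume that there is none. If $a$ is the identity, each lattice is generated in a single degree. It is then spanned by the $u_o$, and any $\nu$ works. Otherwise $a$ has a \emph{turnback}, which is an arc joining adjacent endpoints $k,k+1$ on the top or bottom of a box. Let $E_k\subset E$ be the set where $\eps_k\ne\eps_{k+1}$, and let $t_k$ exchange these two signs.

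\emph{Step 1: sliding a turnback.} Slide the turnback along its band until it enters the box from the other side. This gives $D(a')$, with two fewer strands, by planar isotopies and Reidemeister II moves that avoid the punctures. The homotopy equivalences of \cite{BN05} are local, so they induce an isomorphism $\cM_D(a')\to\cM_D(a)$.

Up to signs, the components of a Reidemeister II map are the identity and a saddle followed by a birth. The coefficient of $u_o$ in the image of $u_{o'}$ comes from the first component for parallel strands, and from the second for antiparallel strands. In the second case it is $\pm\kappa$ times a birth coefficient, which is $1$ or $\pm H^{-1}$. It has degree zero, so it is $\pm1$. In both cases the sign depends only on data outside the boxes, and hence only on $\eps(o)$.

For $O$ the slide is a planar isotopy. By induction, we obtain functions $\mu_k,\mu'_k\colon E_k\to\{\pm1\}$ with the following property. We have $\cM_D(a)=\mu_k\cM(a)$ whenever $a$ has a top turnback at $k$, and $\cM_D(a)=\mu'_k\cM(a)$ whenever it has a bottom one. It remains to find $\nu$ such that each $\nu\mu_k$ and each $\nu\mu_k'$ is constant.

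\emph{Step 2: compatibility.} The top-degree part of $\cM(a)$ is spanned by the $b_o$ in which all inessential circles are counterclockwise. The expansion of such a $b_o$ involves exactly those $u_{o'}$ for which $o'$ agrees with $o$ on the essential circles. This gives the following rule.
\begin{quote}
$(*)$ If $a$ has two turnbacks, the product of their functions is unchanged when an inessential circle in the closure of $a$ is reversed.
\end{quote}
Call $k$ and $l$ \emph{distant} if $\{k,k+1\}$ and $\{l,l+1\}$ are disjoint. This includes pairs in different boxes. Apply $(*)$ to the Temperley--Lieb generator at $k$, and to the product of two distant generators. We find that $\mu_k\mu_k'$ is $t_k$-invariant. For distant $k$ and $l$, we find that the product of any two of $\mu_k,\mu'_k,\mu_l,\mu'_l$ is invariant under $t_k$ and $t_l$ on $E_k\cap E_l$.

\emph{Step 3: the function $\nu$.} Put $c_k(\eps)=\mu_k(\eps)\mu_k(t_k\eps)$. For distant $k$ and $l$, Step 2 gives
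\[ c_k(\eps)\,c_l(t_k\eps)=\mu_k(\eps)\,\mu_k(t_kt_l\eps)=c_l(\eps)\,c_k(t_l\eps). \]
Sort $\eps$ by moves $(+,-)\to(-,+)$, and let $\nu(\eps)$ be the product of the $c_k$ along the way. Two different moves available at the same time are distant. So by induction on the number of moves, $\nu$ is well defined. It satisfies $\nu(\eps)\nu(t_k\eps)=c_k(\eps)$. By Step 2, $\nu\mu_k$ and $\nu\mu_k'$ are invariant under $t_k$, and under $t_l$ for distant $l$.

One more move is needed to connect $E_k$, namely $t_{k-1}t_{k+1}$ applied when $\eps_{k-1},\dots,\eps_{k+2}$ alternate. Let $a$ have top arcs $(k,k+1)$ and $(k-1,k+2)$, bottom arcs $(k-1,k)$ and $(k+1,k+2)$, and vertical strands elsewhere. The four arcs close up to one inessential circle, and reversing that circle performs the move. By $(*)$, the move preserves $\mu_k\mu'_{k-1}$. It preserves $\nu\mu'_{k-1}$ by the previous paragraph. So it preserves $\nu\mu_k$, which is therefore constant. The argument for $\nu\mu'_k$ is symmetric.
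\end{proof}

Now let $T$ be arbitrary, and take homology first for the crossings outside the boxes. The result lies in a single degree. So $\Ho(G_w(D;T))$ is the homology of the cube of the modules $\cM_D(a)$, where $a$ runs over the resolutions of $T$. An oriented saddle in a box preserves $\eps(o)$, so it commutes with $\nu$.

Apply Lemma \ref{lem:sign} to $D$ and to $U$, and use the K\"unneth map. We get a homogeneous $\Q[H]$-linear map
\begin{equation}\label{eq:theta}
\Theta\colon\bigotimes_i\Ho(G_{w_i}(U;T_i))\to\Ho(G_w(D;T)).
\end{equation}
It raises $\delta$ by $\sum w_i\rot(D_i)$. After inverting $H$, it sends $\bigotimes_i u_{o_i}$ to $\pm u_o$, where $o=(o_1,\dots,o_m)$.

\begin{proof}[Proof of Proposition \ref{prop:cable}]
Let $D$ be a generic Lagrangian projection. Its blackboard framings are $\tb(\Lambda_i)$, and its rotation numbers are $\rot(\Lambda_i)$. Let $T_i$ be the left-handed full twist on $n_i$ strands. It has writhe $n_i-w_i^2$ in weight $w_i$. So $D(T)$ is a diagram of $C$, with writhe $\sum n_i+w^TQw$.

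The diagram $U(T_i)$ represents an unlink, and it has writhe $n_i$ for every orientation. Let $y_i\in\Ho[U(T_i)]$ correspond to $1\otimes\dots\otimes1$ under an isotopy to the crossingless diagram. It has bidegree $(0,n_i)$, so $\delta(y_i)=0$ by \eqref{eq:deg}. After inverting $H$, it has a nonzero coefficient on every canonical generator.

Put $z=\iota\,\Theta\bigl(\bigotimes_i\pi_i(y_i)\bigr)$. Its localization is a nonzero combination of the $u_o$ of weight $w$. By \eqref{eq:deg} and \eqref{eq:theta}, its quantum degree is
\[ \sum_i n_i+w^TQw+\sum_i w_i\,\rot(\Lambda_i). \]
Setting $H=2$ gives a Lee class of at least this filtration level. Finally, the rotation $(x,y,z)\mapsto(x,-y,-z)$ preserves the contact planes and the oriented framed link type, and it negates all rotation numbers. This gives the other sign.
\end{proof}

\subsection{Proof of Proposition \ref{prop:benn}}\label{sec:benn}
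Take a Weinstein handle decomposition of $W$ with one $0$-handle, and move $L$ off the $2$-handles by a Legendrian isotopy. For each $1$-handle, attach a cancelling Weinstein $2$-handle, away from $L$ and from the other attaching circles \cite{CE12}. This does not change $\tb(L;\alpha)$ or $\rot(L;\alpha)$. By Lemma \ref{lem:basic}(3), we may therefore assume that $W$ is as in (L3), where $L\cup K_1\cup\dots\cup K_m$ is Legendrian in the standard $S^3$ and the framings are $\tb(K_i)-1$.

Put $b=\tb(L;\alpha)+|\rot(L;\alpha)|$. Let $\mathcal O_r$ be the set of orientations of $L_r$ that agree with the given one on $L$ and have weight $a_i$ along each $K_i$. For a nonzero functional $f$ on $\KL(L_r)$, let $\mathrm{ord}(f)$ be the least $q(v)$ with $f(v)\ne0$. We say that $f$ is \emph{supported on $\mathcal O_r$} if it kills all other canonical generators.

Regard each component of $L$ as a cable with one strand, and apply Proposition \ref{prop:cable} to $L_r$. In the notation there, $|L|+w^TQw=\tb(L;\alpha)$. The rotation term is $|\rot(L;\alpha)|$ by \cite[Proposition 2.3]{Gom98}. By duality we obtain a nonzero functional $f_r$, supported on $\mathcal O_r$, with
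\begin{equation}\label{eq:ord}
\mathrm{ord}(f_r)\ge b+n(r).
\end{equation}

We compare $f_r$ with $\lambda_r=\lambda_\alpha\circ\Phi_r$. By (L2) and (L3), $\lambda_r$ is nonzero, is supported on $\mathcal O_r$, and kills the image of every undotted annulus map. These properties determine it up to a scalar. Indeed, an element of $\mathcal O_r$ reverses equally many positive and negative parallels of each $K_i$. By (L1), an annulus joining a positive and a negative parallel fixes the ratio of the two values related by reversing that pair. Such reversals connect $\mathcal O_r$.

Put $d_r=\mathrm{ord}(\lambda_r)-n(r)$. By (L3), $d_r$ is nonincreasing in each $r_i$, and $s^-(W;L;\alpha)=\inf_rd_r$.

Compose $f_r$ with undotted annulus maps for as long as this can be done with a nonzero result. Each composition preserves the support condition and does not lower the order. We end at a nonzero multiple of $\lambda_{r'}$ for some $r'\le r$. So \eqref{eq:ord} gives
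\[ d_0\ge d_{r'}\ge b+2\sum_i(r_i-r_i'). \]
Thus $r-r'$ is bounded independently of $r$. As all $r_i$ tend to infinity, so do all $r'_i$. Since $d_{r'}\ge b$, monotonicity gives $\inf_rd_r\ge b$. \qed

\section{The Seifert genus and the Thurston norm}\label{sec:main}

\subsection{Proof of Theorems \ref{thm:genus} and \ref{thm:norm}}
Let $S\subset M$ be as in Theorem \ref{thm:stein}(2), and put $L=\partial S$. In the setting of Theorem \ref{thm:norm}, such a surface exists for every $\phi\ne0$ \cite{Thu86}. Closed components can be discarded, because $\Ho_2(M)$ is generated by the boundary tori. There are no disk components, so $\|\phi\|=-\chi(S)$.

Give $M\times I$ the Weinstein structure of Theorem \ref{thm:stein}(2). Reflecting $I$ if necessary, we may prescribe its orientation. The boundary of a Liouville hypersurface is a transverse link. All singularities of the characteristic foliation are positive, so its self-linking number is $-\chi(S)$. After a Legendrian approximation and an ambient isotopy, $L$ is Legendrian and
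\begin{equation}\label{eq:sharp}
\tb(L;[S])+|\rot(L;[S])|\ge-\chi(S).
\end{equation}

Any other class $\alpha$ with boundary $[L]$ differs from $[S]$ by a combination of boundary tori. In $M\times I$ these tori have zero intersection with $S$ and with each other, and $c_1$ vanishes on them. So \eqref{eq:sharp} also holds for $\alpha$. Proposition \ref{prop:benn} gives
\[ s^-(M\times I;L;\alpha)\ge-\chi(S). \]
Equality holds for $\alpha=[S]$ by Lemma \ref{lem:basic}(2). This is the formula in Theorem \ref{thm:norm}.

For a Seifert surface of minimal genus, parts (1) and (2) of Lemma \ref{lem:basic} now give
\[ s(E_K\times I;\ell)=2-\chi(S)=2g(K)+1. \]

It remains to show that $S$ is nonzero in $\SK(M\times I;L)$. Let $W'\supset M\times I$ be the Weinstein domain without $1$-handles from Section \ref{sec:benn}. Then $s^-(W';L;[S])\ge-\chi(S)$. Make $S$ transverse to the cocores, so that its part in $B^4$ is bounded by some $L_r$. This part defines a Lee cycle of degree at most $n(r)-\chi(S)$. Its component in that degree is a Khovanov cycle representing $S$.

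Suppose that $S$ is zero in $\SK(M\times I;L)$. Then it is zero in $\SK(W';L)$. Apply the composite in (L4) to the Lee cycle. The leading term becomes a boundary, so the Lee class drops in filtration. Hence $q(S)<-\chi(S)$ in $\SL(W';L)$. Since $\lambda_{[S]}(S)\ne0$, this contradicts the bound on $s^-$. \qed

\subsection{Proof of Theorem \ref{thm:classical}}
Draw $V$ in $S^3$ by the mirror of $e_0$. A Kirby diagram of $E_K\times I$ has a dotted circle around each handle of $V$, and $2$-handles along the curves $b_i$, framed by $\partial V$. Let $W_k$ be obtained by attaching a $(-k)$-framed $2$-handle along a meridian of each dotted circle.

Cancelling the $1$-handles puts $k$ left-handed twists into each handle of $V$. So $W_k$ has the form in (L3). For $L=\ell$ and $r=(r,\dots,r)$, the link $L_r$ is the mirror of $e_k(C_r)$, and $n(r)=|C_r|-1$. By (L1), its canonical generator has degree $q(x_o)=1-s(e_k(C_r))$.

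Give $E_K\times I$ a Weinstein structure with the orientation of this diagram, such that \eqref{eq:sharp} holds for a minimal genus Seifert surface $S$. Make the meridians Legendrian in the complement of $\ell$. For all $k$ at least some $k_0$, we can stabilize them to have contact framing $1-k$. Then $W_k$ is a Weinstein domain. By (L2), $\Phi_r(x_o)$ is a nonzero multiple of $x_{[S],0}$. So Proposition \ref{prop:benn} and Lemma \ref{lem:basic}(1) give
\[ q(x_o)-n(r)\ge s(W_k;\ell;[S])\ge2g(K)+1. \]

For the reverse inequality, make $S$ transverse to the cocores of the handles along the $b_i$. This does not involve $k$. Finger moves add cancelling pairs of intersection points. So for every $r$ at least some $r_0$, the link $L_r$ bounds a connected surface in $B^4$ of Euler characteristic $1-2g(K)-n(r)$. By Lemma \ref{lem:basic}(2) for $B^4$, we have $q(x_o)\le2g(K)+1+n(r)$.

Therefore $1-s(e_k(C_r))=2g(K)+|C_r|$. \qed

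\section{Further Questions}\label{sec:q}

Our proof does not cover closed $3$-manifolds. For closed $Y$, the product $Y\times I$ has disconnected boundary, so it is never a Weinstein domain.

\begin{question}
Let $Y$ be closed and irreducible. Is $s^-(Y\times I;\alpha)$ equal to the Thurston norm of $\alpha$?
\end{question}

The constant $k_0$ in Theorem \ref{thm:classical} comes from a hierarchy, and we have not estimated it.

\begin{question}
How large must $k_0$ and $r_0$ be, in terms of the Heegaard diagram?
\end{question}

Knot Floer homology also detects fiberedness, which suggests the following.

\begin{question}
Does $\SK(E_K\times I;\ell)$ determine whether $K$ is fibered?
\end{question}

\end{document}
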